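\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\spa}{\mathrm{span}}

\begin{document}
\title{On deep holes and covering radii of Reed--Solomon codes over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A deep hole of a code is a word whose distance to the code equals the covering radius. Cheng and Murray conjectured that the deep holes of the Reed--Solomon code of length $q$ and dimension $k$ are exactly the polynomials of degree $k$. A related conjecture asserts that the projective Reed--Solomon code of length $q+1$ has covering radius $q-k$, or equivalently, that normal rational curves are complete arcs. Both were known over prime fields, but remained open over general fields. In this paper, we prove both conjectures for every prime power $q\ge 2^{30}$, apart from the classical exceptions in even characteristic. The main tool is the Shared Column Lemma, which reduces the covering problem to a small set of reserved columns. Furthermore, using Weil's bound, we determine for each fixed $s$ and large $q$ all words at distance more than $n-k-s$ from such a code of length $n$, provided that $(\ln q)^4\le k\le n-4s$. In particular, this classifies the deep holes of projective Reed--Solomon codes for $(\ln q)^4\le k\le q-7$.
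\end{abstract}

\section{Introduction}\label{sec:intro}

The distance $d(u,C)$ from a word $u\in\F_q^n$ to a linear code $C$ is the number of symbols that a nearest-codeword decoder has to change. Its largest value is the covering radius $\rho(C)$, and the words attaining it are the \emph{deep holes} of $C$ \cite{CHLL}. These words are hard to describe even for Reed--Solomon codes: for general evaluation sets, recognizing them is NP-hard \cite{GV}.

For the classical evaluation sets a simple answer is expected. Write $\RS(D,k)$ for the Reed--Solomon code of dimension $k$ on a set $D\subseteq\PP^1=\F_q\cup\{\infty\}$. Cheng and Murray \cite{CM} conjectured that the deep holes of $\RS(\F_q,k)$ are exactly the polynomials of degree $k$. Wu and Hong \cite{WH} made a similar conjecture for $D=\F_q^*$. For the projective code $\RS(\PP^1,k)$, the covering radius itself is in question. It is conjectured to be $q-k$, and D\"ur \cite{Dur} showed that this is equivalent to the completeness of the normal rational curve in $\PG(q-k,q)$. In each case $2\le k\le |D|-2$, and for even $q$ one must exclude $k=2$ and $k=|D|-3$, where hyperovals give counterexamples.

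These problems have been approached from both ends of the range of $k$. For $k$ up to a constant multiple of $\sqrt q$, they follow from the theory of large arcs \cite{Thas,ST93,HS}. For $k$ above roughly $q/2$, they were solved by Seroussi and Roth \cite{SR} and Kaipa \cite{Kaipa}. For prime $q$, they follow from Ball's theorem \cite{Ball}; see \cite{ZCL}. The work closest to ours is that of Storme and Thas \cite{ST91}, Storme \cite{Storme}, and Bartoli, Davydov, Marcugini and Pambianco \cite{BDMP}. It proves completeness for $k$ above a constant multiple of $\sqrt{q\ln q}$, using small subsets of a conic such as those obtained probabilistically by Kov\'acs \cite{Kovacs}. The two ranges do not meet when $q$ is a large power of a fixed prime. Less is known about the deep holes of $\RS(\PP^1,k)$: Zhang, Wan and Kaipa \cite{ZWK} constructed several families and classified them for redundancy at most four. Finally, character sums give the distance to the code of words defined by polynomials or rational functions of restricted degree \cite{CW,LW,ZW}, but these results do not apply to arbitrary words.

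Our approach has a parallel in the study of generalized covering radii of BCH codes by Xiong and Yip \cite{XY}; see \cite{XYZ,BZ,LX} for later developments. They obtain lower bounds from supercodes. For upper bounds, they let all target syndromes share one parity-check column, complete each target with two private columns, and use Weil-type estimates to find a shared column that suits every target. Our division of columns is similar. Almost all columns come from a shared pool, and each syndrome is completed by a few private columns from one small reserved set. With two private columns this is the conic method described above, and the reserved set must have more than $\sqrt{2q}$ points. With three or more, it can be much smaller. Our main contributions are as follows.

\begin{itemize}
\item \textbf{Deep holes and the covering radius:} For every $q\ge2^{30}$ and every $D$ with $|D|\ge q-1$, we determine all words at distance $|D|-k$ from $\RS(D,k)$, outside the hyperoval exceptions (Theorem~\ref{thm:main}). This proves all three conjectures above for these fields.

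\item \textbf{General bounds for large $q$:} Fix $s$, and let $n=|D|\ge q-1$ and $(\ln q)^4\le k\le n-4s$. We show that for large $q$, every word at distance more than $n-k-s$ from the code is given by a rational function with a denominator of degree at most $s$, and we find its exact distance (Theorem~\ref{thm:general}). The case $s=2$ classifies the deep holes of projective Reed--Solomon codes in this range.
\end{itemize}

Section~\ref{sec:pre} fixes notation and collects the results that we quote. Section~\ref{sec:deep} proves the Shared Column Lemma and applies it to deep holes. Section~\ref{sec:general} treats general $s$, and Section~\ref{sec:con} lists what remains open. The appendix proves a classical lemma on binary forms in the generality that we need.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

Let $V_m$ be the space of homogeneous polynomials of degree $m$ in $\F_q[X,Y]$, and let $V_m^*$ be its dual. For a form $g$, put $g(x)=g(x,1)$ if $x\in\F_q$, and $g(\infty)=g(1,0)$. Define
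\[
\ell_x=X-xY\quad(x\in\F_q),\qquad \ell_\infty=Y,\qquad \ell_S=\prod_{x\in S}\ell_x\quad(S\subseteq\PP^1).
\]
A form is \emph{$D$-split} if it is a nonzero scalar multiple of $\ell_S$ for some $S\subseteq D$.

\subsection{Reed--Solomon Codes}

Throughout the paper,
\[
C=\RS(D,k)=\{(g(x))_{x\in D}:g\in V_{k-1}\},\qquad n=|D|\ge q-1,\qquad r=n-k\ge2 .
\]
This code is MDS, so its minimum distance is $r+1$, and $d(u,C)\le r$ for every word $u$. An invertible linear change of $X,Y$ moves $D$ by a projectivity and replaces $C$ by a monomially equivalent code. All notions below are invariant under such a change.

There are nonzero constants $v_x$, independent of $k$, such that $\sum_{x\in D}v_xg(x)=0$ for all $g\in V_{n-2}$. Thus the dual code of $C$ consists of the words $(v_xg(x))_{x\in D}$ with $g\in V_{r-1}$. We may therefore view the syndrome of $u$ as the functional
\[
\lambda_u\in V_{r-1}^*,\qquad \lambda_u(g)=\sum_{x\in D}v_xu_xg(x).
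\]
The map $u\mapsto\lambda_u$ is onto and has kernel $C$. Up to scalars, the parity-check columns are the evaluation functionals at the points of $D$.

\subsection{Syndromes and Binary Forms}

For $\lambda\in V_m^*$, let $I(\lambda)$ be the homogeneous ideal with components
\[
I_i(\lambda)=\{g\in V_i:\lambda(gV_{m-i})=0\}\quad(i\le m),\qquad I_i(\lambda)=V_i\quad(i>m).
\]
Let $b(\lambda)$ be the least degree of a nonzero form in $I(\lambda)$. The next result goes back to Sylvester (see \cite[Section 1.3]{IK}). A proof over any field is given in Appendix~\ref{app}.

\begin{lem}\label{lem:syl}
If $\lambda\in V_m^*$ is nonzero, then $I(\lambda)=(\sigma,\tau)$ for coprime forms $\sigma,\tau$ with
\[
b(\lambda)=\deg\sigma\le\deg\tau,\qquad \deg\sigma+\deg\tau=m+2 .
\]
\end{lem}

For $S\subseteq D$ with $|S|\le r-1$, the evaluations at $S$ span the annihilator of $\ell_SV_{r-1-|S|}$. Hence
\begin{equation}\label{eq:dist}
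d(u,C)=\min\{|S|:S\subseteq D,\ \ell_S\in I(\lambda_u)\}.
\end{equation}
We write $b(u)=b(\lambda_u)$. For $u\notin C$, we call the generator $\sigma$ of $I(\lambda_u)$ the \emph{denominator} of $u$. It is unique up to a scalar when $2b(u)\le r$. The name is explained by the following equivalence, which follows from the description of the dual code: for a form $g$ of degree less than $r$,
\begin{equation}\label{eq:rat}
g\in I(\lambda_u)\iff (g(x)u_x)_{x\in D}\in\RS(D,k+\deg g).
\end{equation}
So $u$ agrees with a rational function with denominator $\sigma$, away from the zeros of $\sigma$.

\subsection{Arcs in Projective Spaces}

An \emph{arc} in $\PG(k,q)$ is a set of points any $k+1$ of which are independent. It is \emph{complete} if it lies in no larger arc. A \emph{normal rational curve} is a projective image of
\[
\{(1,y,\dots,y^k):y\in\F_q\}\cup\{(0,\dots,0,1)\}.
\]
For even $q$ and a power of two $\kappa$ with $2\le\kappa\le q/2$, put
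\[
\Gamma_\kappa=\{(1,y,y^\kappa,y^{\kappa+1}):y\in\F_q\}\cup\{(0,0,0,1)\}.
\]
On each of these sets, $\mathrm{PGL}_2(\F_q)$ acts transitively through projectivities of the ambient space. We use the following weak form of results of Thas, Storme and Thas, and Casse and Glynn; see also the survey \cite{HS}.

\begin{lem}[\cite{Thas,ST93,CG}]\label{lem:arcs}
Let $2\le k\le\sqrt q/4$, and let $K$ be an arc with at least $q$ points in $\PG(k,q)$.
\begin{itemize}
\item[(i)] If $q$ is odd or $k\ge4$, then $K$ lies in a normal rational curve.
\item[(ii)] If $q$ is even and $k=3$, then $K$ lies in a projective image of some $\Gamma_\kappa$.
\end{itemize}
\end{lem}

\subsection{Character Sums and Janson's Inequality}

\begin{lem}[Weil; see {\cite[Theorem 2.1]{Wan}}]\label{lem:weil}
Let $\sigma\in\F_q[X]$ have degree $b\ge1$, and let $\chi$ be a nontrivial character of $(\F_q[X]/(\sigma))^*$, extended by zero. Then
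\[
\Big|\sum_{x\in\F_q}\chi(X-x)\Big|\le(b-1)\sqrt q .
\]
\end{lem}

\begin{lem}[Janson; see {\cite[Theorem 2.18]{JLR}}]\label{lem:janson}
Let $\mathcal H$ be a family of subsets of a finite set, and let $T$ contain each element independently with probability $p$. Put
\[
\Lambda=\sum_{A\in\mathcal H}p^{|A|},\qquad \Delta=\sum_{A\cap B\ne\emptyset}p^{|A\cup B|},
\]
where the second sum is over ordered pairs from $\mathcal H$, including $A=B$. Then $T$ contains no member of $\mathcal H$ with probability at most $\exp(-\Lambda^2/\Delta)$.
\end{lem}

\section{Deep holes of $\RS(D,k)$}\label{sec:deep}

\subsection{The Shared Column Lemma}

We begin with the lower bound. When $\sigma$ has no zero on $D$, it is the supercode bound, since by \eqref{eq:rat} the word $u$ lies in the MDS supercode $\sigma^{-1}\RS(D,k+\deg\sigma)$.

\begin{lem}\label{lem:lower}
Let $u\notin C$ have denominator $\sigma$. If $\sigma$ is $D$-split, then $d(u,C)=b(u)$. Otherwise $d(u,C)\ge r+1-b(u)$.
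\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:dist}. For the second, Lemma~\ref{lem:syl} shows that every form in $I(\lambda_u)$ of degree less than $r+1-b(u)$ is a multiple of $\sigma$. If such a form is $D$-split, then so is $\sigma$.
\end{proof}

For $\nu\in V_m^*$ and $A\subseteq\PP^1$ with $|A|\le m$, define $\nu_A\in V_{m-|A|}^*$ by $\nu_A(g)=\nu(\ell_Ag)$, and write $\nu_x=\nu_{\{x\}}$. This is the syndrome that is left once the columns in $A$ have been used. Clearly $g\in I(\nu_A)$ implies $\ell_Ag\in I(\nu)$.

\begin{lem}\label{lem:contract}
Let $m\ge2s+1$, and let $\nu\in V_m^*$ satisfy $b(\nu)>s$. Then $b(\nu_x)>s$ for all but at most $s+1$ points $x\in\PP^1$.
\end{lem}

\begin{proof}
Write $I(\nu)=(\sigma,\tau)$. If $b(\nu_x)\le s$, then $\ell_xg\in I_{s+1}(\nu)$ for some nonzero $g\in V_s$. This forces $\deg\sigma=s+1$ and $\deg\tau=m+1-s>s+1$. So $\ell_xg$ is a scalar multiple of $\sigma$, and $x$ is a zero of $\sigma$.
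\end{proof}

Call a set $T\subseteq D$ \emph{$(j,s)$-complete} if, for every $\mu\in V_j^*$ with $b(\mu)>s$, there is $S\subseteq T$ with $|S|=j+1-s$ and $\ell_S\in I(\mu)$. The definition does not involve $k$.

\begin{lem}[The Shared Column Lemma]\label{lem:shared}
Let $2s\le j\le r-1$. Suppose that $D$ contains a $(j,s)$-complete set $T$ with $|T|\le k+j-s$. Then every word $u$ with $b(u)>s$ satisfies $d(u,C)\le r-s$.
\end{lem}

\begin{proof}
We choose a set $A\subseteq D\setminus T$ of size $r-1-j$, one point at a time, keeping $b((\lambda_u)_A)>s$. Before each choice, the current functional is defined on some $V_m$ with $m\ge j+1\ge2s+1$. The number of unused points of $D\setminus T$ is at least
\[
n-|T|-(r-2-j)=k+j+2-|T|\ge s+2 .
\]
So Lemma~\ref{lem:contract} provides the next point.

At the end, $\mu=(\lambda_u)_A$ lies in $V_j^*$ and $b(\mu)>s$. Take $S\subseteq T$ with $|S|=j+1-s$ and $\ell_S\in I(\mu)$. Then $\ell_{A\cup S}\in I(\lambda_u)$ and $|A\cup S|=r-s$. The result follows from \eqref{eq:dist}.
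\end{proof}

The $(2,1)$-complete sets correspond to the almost complete subsets of a conic in \cite{BDMP}. Their secants must cover the points off the conic, which requires $|T|>\sqrt{2q}$. This is too large to reach the range of Lemma~\ref{lem:arcs}, so we take $j=3$.

\subsection{On large dimensions}

We need two counting lemmas.

\begin{lem}\label{lem:pairs}
Let $\nu\in V_2^*$ satisfy $b(\nu)=2$. For each $y\in\PP^1$ there is exactly one $z\in\PP^1$ with $\nu(\ell_y\ell_z)=0$. Suppose further that $\nu$ is nonzero on some square, and let $B\subseteq\PP^1$ omit at most $e$ points. Then $\nu(\ell_y\ell_z)=0$ for at least $q-1-2e$ ordered pairs of distinct points $y,z\in B$.
\end{lem}

\begin{proof}
Since $I_1(\nu)=0$, the symmetric bilinear form $(g,h)\mapsto\nu(gh)$ on $V_1$ is nondegenerate. This gives the first claim, and $y\mapsto z$ is a bijection of $\PP^1$. Its fixed points are the zeros of the nonzero quadratic form $g\mapsto\nu(g^2)$, so there are at most two. We discard these, together with at most $2e$ values of $y$ for which $y\notin B$ or $z\notin B$.
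\end{proof}

\begin{lem}\label{lem:triples}
Let $q\ge 13$, and let $\mu\in V_3^*$ satisfy $b(\mu)>1$. There is a family $\mathcal H$ of at least $(q-4)(q-11)/6$ three-element subsets of $D$ such that $\mu(\ell_S)=0$ for all $S\in\mathcal H$, and any two members of $\mathcal H$ share at most one point.
\end{lem}

\begin{proof}
Let $D'=\{x\in D:b(\mu_x)=2\}$. By Lemma~\ref{lem:contract}, $D'$ omits at most four points of $\PP^1$. Let $\mathcal H$ consist of all three-element sets $S\subseteq D'$ with $\mu(\ell_S)=0$. By the first part of Lemma~\ref{lem:pairs}, two points lie in at most one member of $\mathcal H$.

There is at most one $x$ for which $\mu_x$ vanishes on all squares. Indeed, if there were two, then $\mu$ would vanish on $X^2V_1+Y^2V_1=V_3$. For each of the at least $q-4$ other points $x\in D'$, apply Lemma~\ref{lem:pairs} to $\mu_x$ with $B=D'\setminus\{x\}$ and $e=5$. This gives at least $(q-4)(q-11)$ ordered triples.
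\end{proof}

\begin{lem}\label{lem:31}
If $q\ge2^{30}$, then $D$ contains a $(3,1)$-complete set $T$ with $|T|\le\sqrt q/4$.
\end{lem}

\begin{proof}
Let $T$ contain each point of $D$ independently with probability $p=0.24/\sqrt q$. Fix $\mu\in V_3^*$ with $b(\mu)>1$, and take $\mathcal H$ from Lemma~\ref{lem:triples}. In the notation of Lemma~\ref{lem:janson},
\[
\Lambda\ge\frac{(q-4)(q-11)}{6}\,p^3\ge0.0023\sqrt q .
\]
Each point lies in at most $q/2$ members of $\mathcal H$, and two distinct members that meet have five points in total. Hence
\[
\Delta\le\Lambda\Big(1+\frac{3q}{2}\,p^2\Big)=1.0864\,\Lambda,
\qquad\text{so}\qquad
\frac{\Lambda^2}{\Delta}\ge\frac{\sqrt q}{480}\ge3\ln q+5 .
\]
The last inequality holds at $q=2^{30}$, where it reads $68.2\ldots\ge67.3\ldots$, and the difference of its two sides increases from there on. Up to scalars there are fewer than $2q^3$ choices of $\mu$. So $T$ fails to be $(3,1)$-complete with probability at most $2e^{-5}<1/2$.

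The size of $T$ has mean at most $0.241\sqrt q$ and variance at most $\sqrt q/4$. By Chebyshev's inequality,
\[
\Pr\big(|T|>\sqrt q/4\big)\le\frac{\sqrt q/4}{(0.009\sqrt q)^2}<\frac{3100}{\sqrt q}<\frac12 .
\]
Some choice of $T$ therefore has both properties.
\end{proof}

\subsection{On small dimensions}

For small $k$ we use the standard passage from deep holes to MDS supercodes and arcs (compare \cite{Kaipa,ZCL}).

\begin{lem}\label{lem:small}
Let $2\le k\le\sqrt q/4$, with $k\ne2$ if $q$ is even. If $d(u,C)=r$, then $b(u)=1$.
\end{lem}

\begin{proof}
The supercode $C'=C+\F_qu$ has dimension $k+1$ and minimum distance $r$, so it is MDS. Take a generator matrix of $C'$ whose first $k$ rows generate $C$, and append the column $P=(0,\dots,0,1)^T$. Since $C$ and $C'$ are both MDS, the columns form an arc $K$ of size $n+1\ge q$ in $\PG(k,q)$. By Lemma~\ref{lem:arcs}, $K$ lies in a set of size $q+1$. Thus $D\ne\PP^1$, and we may assume that $D\subseteq\F_q$.

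Suppose first that $K$ lies in a normal rational curve. By transitivity, we may let $P$ correspond to the parameter $\infty$. The subcode $C$ comes from the linear functionals that vanish at $P$. So there are an injection $y:D\to\F_q$ and a function $\omega:D\to\F_q^*$ such that
\[
C=\spa\{\omega,\omega y,\dots,\omega y^{k-1}\},\qquad C'=C+\F_q\,\omega y^k .
\]
For $0\le i<k$, let $f_i$ be the polynomial of degree less than $k$ that represents $\omega y^i$. The relations $f_{i-1}f_{i+1}=f_i^2$ hold on $D$ and have degree at most $2k-2<n$, so they are polynomial identities. Writing $f_1/f_0=\alpha/\beta$ in lowest terms, we get $f_i=\gamma\alpha^i\beta^{k-1-i}$ for a polynomial $\gamma$. As $\alpha/\beta$ is not constant, comparing degrees shows that $\gamma$ is constant and $\max\{\deg\alpha,\deg\beta\}=1$. Moreover, $\beta$ has no zero on $D$, because $f_0$ has none. Hence $\beta\,\omega y^k=\gamma\alpha^k$ on $D$, and $\beta C'\subseteq\RS(D,k+1)$. Viewing $\beta$ as an element of $V_1$, we conclude from \eqref{eq:rat} that $b(u)=1$.

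It remains to treat even $q$ and $k=3$, with $K$ in a projective image of $\Gamma_\kappa$. In the same way,
\[
\spa\{1,x,x^2\}=C=\spa\{\omega,\omega y,\omega y^\kappa\}.
\]
The relation $1\cdot x^2=x\cdot x$ gives a nonzero quadratic form that vanishes at $(1,y,y^\kappa)$ for at least $q-1$ values of $y$. If $4\le\kappa\le q/4$, this is impossible, since the monomials $1,y,y^2,y^\kappa,y^{\kappa+1},y^{2\kappa}$ have distinct degrees, all at most $q/2$. So $\kappa\in\{2,q/2\}$. In both cases $\Gamma_\kappa$ is a normal rational curve (for $\kappa=q/2$, put $y=z^2$), and the first part of the proof applies.
\end{proof}

\subsection{The classification}

We can now combine the two ranges.

\begin{thm}\label{thm:main}
Let $q\ge2^{30}$, let $D\subseteq\PP^1$ have $n\ge q-1$ points, and let $2\le k\le n-2$. If $q$ is even, assume that $k\notin\{2,n-3\}$. Then a word $u$ has distance $n-k$ from $\RS(D,k)$ if and only if its denominator is $\ell_a$ for some $a\in\PP^1\setminus D$.
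\end{thm}

\begin{proof}
By Lemma~\ref{lem:lower}, a word with denominator $\ell_a$ has distance $1$ if $a\in D$, and distance $r$ otherwise. So it suffices to show that $b(u)>1$ implies $d(u,C)\le r-1$.

If $r=2$, then $b(u)\le1$ for all $u$ by Lemma~\ref{lem:syl}. If $r=3$, then $q$ is odd and the squares span $V_2$. Lemma~\ref{lem:pairs} with $B=D$ then gives $d(u,C)\le2$. Now let $r\ge4$. If $k\le\sqrt q/4$, apply Lemma~\ref{lem:small}. If $k>\sqrt q/4$, apply Lemma~\ref{lem:shared} with $(j,s)=(3,1)$ and the set $T$ of Lemma~\ref{lem:31}.
\end{proof}

\begin{cor}\label{cor:conj}
Under the assumptions of Theorem~\ref{thm:main} on $q$, $n$ and $k$, the following hold.
\begin{itemize}
\item[(i)] The deep holes of $\RS(\F_q,k)$ are the words given by polynomials of degree $k$.
\item[(ii)] The deep holes of $\RS(\F_q^*,k)$ are the words $cx^k+f(x)$ and $cx^{-1}+f(x)$, where $c\ne0$ and $\deg f<k$.
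\item[(iii)] The covering radius of $\RS(\PP^1,k)$ is $q-k$, and normal rational curves in $\PG(q-k,q)$ are complete arcs.
\end{itemize}
\end{cor}

\begin{proof}
Parts (i) and (ii) follow from \eqref{eq:rat}, with $a=\infty$ and $a\in\{0,\infty\}$ respectively. In (iii) there is no point $a\notin D$, so $\rho(C)\le r-1=q-k$. In other words, every point of $\PG(q-k,q)$ lies in the span of $q-k$ points of the curve, which is therefore complete. For the lower bound, take an irreducible $\sigma\in V_2$. The code $C'=\sigma^{-1}\RS(\PP^1,k+2)$ properly contains $C$ and has minimum distance $r-1$, so $\rho(C)\ge r-1$.
\end{proof}

We remark that (iii) completes the hierarchy of generalized covering radii of $\RS(\PP^1,k)$. Here $\rho_t(C)$ is the least $R$ such that any $t$ syndromes lie in the span of some $R$ parity-check columns. The Generalized Supercode Lemma \cite{XY} bounds $\rho_2(C)$ from below by the second generalized Hamming weight of $C'$, which is $r$. Thus $\rho_t(C)=q+1-k$ for all $t\ge2$.

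\section{General bounds on $d(u,C)$}\label{sec:general}

We now fix $s\ge1$ and apply the Shared Column Lemma with more private columns. In this section $q$ is sufficiently large in terms of $s$, and $o(1)$ tends to zero as $q\to\infty$, uniformly in all parameters other than $s$.

\subsection{Counting split forms}

Let $4s-1\le j\le\ln q$, and let $\mu\in V_j^*$ satisfy $b(\mu)>s$. Write $I(\mu)=(\sigma,\tau)$ and put
\[
b=\deg\sigma,\qquad c=\deg\tau=j+2-b,\qquad w=j+1-s .
\]
Since $b<q$, we may choose coordinates so that $\sigma(\infty)\ne0$. Let
\[
D'=\{x\in D\cap\F_q:\sigma(x)\ne0\},\qquad\text{so that}\quad |D'|\ge q-2-b\ge q/2 .
\]
For $0\le i\le w$ and $x_1,\dots,x_i\in D'$, let $\theta(x_1,\dots,x_i)$ be the probability that $\ell_{x_1}\cdots\ell_{x_w}\in I(\mu)$ when $x_{i+1},\dots,x_w$ are independent and uniform in $D'$.

\begin{lem}\label{lem:char}
There is a number $\theta^*\ge q^{-s}/2$ such that, for all $i$ and all $x_1,\dots,x_i\in D'$,
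\[
\Big|\frac{\theta(x_1,\dots,x_i)}{\theta^*}-1\Big|\le3(j+2)^j\,q^{-(c-2s-i)/2}.
\]
\end{lem}

\begin{proof}
Set $Y=1$. Then $\sigma$ is a polynomial of degree exactly $b$, coprime to $\tau$. Put $a=w-c=b-s-1\ge0$, so that $I_w(\mu)=\sigma V_{w-b}+\tau V_a$. Let
\[
G=(\F_q[X]/(\sigma))^*/\F_q^*,
\]
and let $H\subseteq G$ be the set of classes of the monic polynomials of degree at most $a$ that are coprime to $\sigma$. These classes are distinct, because $a<b$. For $x_1,\dots,x_w\in D'$,
\[
\ell_{x_1}\cdots\ell_{x_w}\in I(\mu)\iff \prod_{l=1}^w(X-x_l)\in\tau H\ \text{ in }G .
\]
Each irreducible factor of $\sigma$ divides at most a fraction $1/q$ of the monic polynomials of degree $a$. Hence $q^a(1-b/q)\le|H|\le2q^a$. Also $|G|\le q^b/(q-1)$. Therefore
\[
\theta^*:=\frac{|H|}{|G|}\ge q^{-s}\Big(1-\frac1q\Big)\Big(1-\frac bq\Big)\ge\frac{q^{-s}}2 .
\]

For a character $\chi$ of $G$, put
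\[
\widehat H(\chi)=\sum_{h\in H}\overline{\chi(h)},\qquad W(\chi)=\frac1{|D'|}\sum_{x\in D'}\chi(X-x).
\]
By orthogonality,
\[
\theta(x_1,\dots,x_i)=\theta^*+\frac1{|G|}\sum_{\chi\ne1}\overline{\chi(\tau)}\,\widehat H(\chi)\,W(\chi)^{w-i}\prod_{l=1}^i\chi(X-x_l).
\]
Apart from zeros of $\sigma$, the set $D'$ omits at most two points of $\F_q$. So for $\chi\ne1$, Lemma~\ref{lem:weil} gives
\[
|W(\chi)|\le\frac{(b-1)\sqrt q+2}{q/2}\le\frac{2b}{\sqrt q}\le\frac{j+2}{\sqrt q}.
\]
By Parseval's identity and the Cauchy--Schwarz inequality, $|G|^{-1}\sum_\chi|\widehat H(\chi)|\le\sqrt{|H|}$. Since $w\le j$ and $w-a=c$, the contribution of the nontrivial characters is at most
\[
\sqrt2\,q^{a/2}(j+2)^jq^{-(w-i)/2}=\sqrt2\,(j+2)^jq^{-(c-i)/2}
\]
in absolute value. Dividing by $\theta^*\ge q^{-s}/2$ completes the proof.
\end{proof}

Let $\mathcal E$ be the set of tuples $(x_1,\dots,x_w)\in(D')^w$ with distinct entries and $\ell_{x_1}\cdots\ell_{x_w}\in I(\mu)$.

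\begin{lem}\label{lem:count}
We have $|\mathcal E|=(1+o(1))\,\theta^*n^w$. In particular, $D$ is $(j,s)$-complete whenever $4s-1\le j\le\ln q$.
\end{lem}

\begin{proof}
The integer $c$ is at least $(j+2)/2$. If $j=4s-1$, this gives $c-2s\ge1$. If $j\ge4s$, it gives $c-2s\ge1+(j-4s)/2$. In both cases $c-2s\ge j/(4s)$. Thus
\[
\eta:=3(j+2)^jq^{-(c-2s)/2}\le3\big((j+2)q^{-1/(8s)}\big)^j\le 3q^{-1/(9s)},
\]
and $j^2\eta=o(1)$.

Take a uniform tuple in $(D')^w$. By Lemma~\ref{lem:char} with $i=0$, its product lies in $I(\mu)$ with probability $(1+o(1))\theta^*$. By the same lemma with $i=2$, the probability that this happens and some two entries coincide is at most
\[
\binom w2\frac1{|D'|}\max_{x\in D'}\theta(x,x)\le\frac{j^2}{q}\,\theta^*(1+q\eta)=o(1)\,\theta^* .
\]
Finally, $|D'|^w=(1+o(1))n^w$, because $n-|D'|\le b+1$ and $b,w\le\ln q$.
\end{proof}

\subsection{Upper bound for large $q$}

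\begin{lem}\label{lem:sample}
There is an integer $j$ with $4s\le j\le\ln q$ such that $D$ contains a $(j,s)$-complete set of size at most $(\ln q)^4$.
\end{lem}

\begin{proof}
Let $i_0$ be the least positive integer with $i_0!\ge q^s$, and put $j=4(i_0+2s)$ and $w=j+1-s$. By Stirling's formula, $j=O_s(\ln q/\ln\ln q)$. In particular $j\le\ln q$.

Fix $\mu\in V_j^*$ with $b(\mu)>s$, and keep the notation above. For $i\le i_0$ we have $c-2s-i\ge j/4$. The error in Lemma~\ref{lem:char} is then at most $3((j+2)q^{-1/8})^j\le1$, so
\begin{equation}\label{eq:cond}
\theta(x_1,\dots,x_i)\le2\theta^*\qquad(i\le i_0).
\end{equation}

Draw a $w\times w$ array $(x_{l,m})$ of independent uniform points of $D$. For each map $f:\{1,\dots,w\}\to\{1,\dots,w\}$, let $A_f$ be the event that $(x_{1,f(1)},\dots,x_{w,f(w)})\in\mathcal E$. Let $Z$ be the number of these events that occur. By Lemma~\ref{lem:count}, each has the same probability $\pi=(1+o(1))\theta^*$, and $\E Z=w^w\pi$.

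Given $f$, at most $\binom wiw^{w-i}\le w^w/i!$ maps $f'$ agree with $f$ in exactly $i$ places. For such a map, the other $w-i$ entries selected by $f'$ are independent of those selected by $f$. Hence \eqref{eq:cond} gives $\Pr(A_{f'}\mid A_f)\le2\theta^*$ when $i\le i_0$. For $i>i_0$ we bound this probability by $1$, and use
\[
\sum_{i>i_0}\frac1{i!}\le\frac1{i_0!}\le q^{-s}\le2\theta^* .
\]
It follows that
\[
\frac{\E Z^2}{(\E Z)^2}\le\frac1\pi\Big(2\theta^*\sum_{i\le i_0}\frac1{i!}+2\theta^*\Big)\le(2e+2)(1+o(1))\le8 .
\]
By the Cauchy--Schwarz inequality, $\Pr(Z>0)\ge1/8$.

The distribution of the array does not depend on $\mu$. Let $T$ be the set of entries of $M=\lceil8(j+1)\ln q\rceil$ independent arrays. For each $\mu$, the probability that $T$ contains no suitable set $S$ is at most $(7/8)^M<q^{-(j+1)}$. There are at most $q^{j+1}$ choices of $\mu$, so some $T$ is $(j,s)$-complete. Its size is at most
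\[
w^2M=O_s\big((\ln q)^4/(\ln\ln q)^3\big),
\]
which is less than $(\ln q)^4$ for large $q$.
\end{proof}

\begin{thm}\label{thm:general}
For every $s\ge1$ there is $q_0(s)$ with the following property. Let $q\ge q_0(s)$, let $D\subseteq\PP^1$ have $n\ge q-1$ points, and let $C=\RS(D,k)$ with $(\ln q)^4\le k\le n-4s$.
\begin{itemize}
\item[(i)] If $b(u)>s$, then $d(u,C)\le n-k-s$.
\item[(ii)] For $1\le b\le s$, we have $d(u,C)=n-k+1-b$ if and only if the denominator of $u$ has degree $b$ and is not $D$-split.
\item[(iii)] For $1\le b\le s$, the number of cosets of $C$ of minimum weight $n-k+1-b$ is
\[
q^{2b}-q^{2b-2}-\binom nb(q-1)^b .
\]
\end{itemize}
\end{thm}

\begin{proof}
(i) If $r-1\le\ln q$, then $D$ is $(r-1,s)$-complete by Lemma~\ref{lem:count}, and the claim follows from \eqref{eq:dist}. If $r-1>\ln q$, apply Lemma~\ref{lem:shared} to the set given by Lemma~\ref{lem:sample}.

(ii) We may take $q_0(s)$ to be nondecreasing in $s$. Suppose that the denominator of $u$ has degree $b\le s$ and is not $D$-split. Lemma~\ref{lem:lower} gives $d(u,C)\ge r+1-b$. The reverse inequality is trivial for $b=1$, and for $b\ge2$ it is part (i) with $b-1$ in place of $s$.

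Conversely, suppose that $d(u,C)=r+1-b$ with $b\le s$. Then $1\le b(u)\le s$ by (i). Since $d(u,C)>s$, the denominator is not $D$-split. The previous paragraph now shows that $b(u)=b$.

(iii) Let $N_i$ be the number of $\lambda\in V_{r-1}^*$ with $b(\lambda)=i$, so that $N_0=1$. These numbers are classical \cite{Elkies}, and can be found as follows. Count pairs $(g,\lambda)$ with $g\in I_b(\lambda)$ nonzero, taking $g$ up to scalars. Each $g$ occurs with $q^b$ functionals. If $b(\lambda)=i\le b$, then $\dim I_b(\lambda)=b-i+1$ by Lemma~\ref{lem:syl}. Hence
\[
q^b\,\frac{q^{b+1}-1}{q-1}=\sum_{i=0}^bN_i\,\frac{q^{b-i+1}-1}{q-1}\qquad(1\le b\le s),
\]
and this recursion has the solution $N_b=q^{2b}-q^{2b-2}$. By Lemma~\ref{lem:lower}, the cosets whose denominator is $D$-split of degree $b$ are exactly those of minimum weight $b$. There are $\binom nb(q-1)^b$ of them, since $2b\le r$. Subtracting this number from $N_b$ and using (ii) proves (iii).
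\end{proof}

For $D=\PP^1$, every nonzero linear form is $D$-split. Taking $s=2$, we obtain the following classification. The deep holes that appear in it were constructed in \cite{Kaipa,ZWK}; the new assertion is that there are no others.

\begin{cor}
Let $q$ be sufficiently large and $(\ln q)^4\le k\le q-7$. A word is a deep hole of $\RS(\PP^1,k)$ if and only if its denominator is an irreducible quadratic form or a scalar multiple of the square of a linear form. The deep holes form $q(q-1)(q+1)^2/2$ cosets.
\end{cor}

\section{Conclusion}\label{sec:con}

We combined supercode lower bounds with the Shared Column Lemma to study the distance from a word to a Reed--Solomon code. With three private columns, this proves the conjectures of Cheng--Murray and Wu--Hong, and the completeness of normal rational curves, over every field of order at least $2^{30}$, apart from the hyperoval exceptions. With more private columns and Weil's bound, it identifies all words whose distance is within a fixed amount of the redundancy.

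Two questions remain. First, our argument does not cover the finitely many non-prime fields of order less than $2^{30}$. Second, for $s\ge2$ we have no counterpart of Lemma~\ref{lem:arcs}, so Theorem~\ref{thm:general} leaves the dimensions $k<(\ln q)^4$ open. It would be interesting to know whether a lower bound on $k$ that depends only on $s$ is enough.

\appendices
\section{}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:syl}]
Write $I=I(\lambda)$ and $h(i)=\dim V_i/I_i$, with $h(i)=0$ for $i<0$. For $0\le i\le m$, $h(i)$ is the rank of the pairing $(f,g)\mapsto\lambda(fg)$ on $V_i\times V_{m-i}$. So $h(i)=h(m-i)$ for all $i$.

Let $\sigma\in I$ be a nonzero form of least degree $b$, and put $c=m+2-b$. Then $h(i)=i+1$ for $-1\le i<b$, and by symmetry
\begin{equation}\label{eq:h}
h(i)=m+1-i\qquad(c-1\le i\le m+1).
\end{equation}
In particular $b=h(c-1)\le c$. Also $\dim I_c=c-b+2$, which exceeds $\dim\sigma V_{c-b}$. So there is $\tau\in I_c$ that is not divisible by $\sigma$.

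Suppose that $g=\gcd(\sigma,\tau)$ has degree $\delta\ge1$. Then $\delta<b$. The coprime forms $\sigma/g$ and $\tau/g$ generate all forms of degree at least $m+1-2\delta$, and in particular all of $V_{m-\delta}$. Thus $gV_{m-\delta}\subseteq I_m$, so $g\in I$. This contradicts the choice of $b$. Hence $\sigma$ and $\tau$ are coprime.

It follows that $(\sigma,\tau)_i$ has codimension $m+1-i$ in $V_i$ for $c-1\le i\le m+1$. By \eqref{eq:h}, $(\sigma,\tau)_i=I_i$ for all $i\ge c-1$. Finally, let $f\in I_i$ with $i<c-1$. Then $fX^{c-1-i}$ and $fY^{c-1-i}$ lie in $I_{c-1}$, so both are divisible by $\sigma$. Therefore $\sigma$ divides $f$.
\end{proof}

\end{document}
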